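\documentclass[10pt]{article}
\title{\textsc{Iterated Chv\'atal-Gomory closures\\ are determined by segments}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\newcommand{\rmcmd}[1]{\mathop{\mathrm{#1}}\nolimits}
\newcommand{\conv}{\rmcmd{conv}}
\newcommand{\lin}{\rmcmd{lin}}
\newcommand{\rec}{\rmcmd{rec}}
\newcommand{\rk}{\rmcmd{rk}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\natur}{\mathbb{N}}
\newcommand{\integer}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\term}[1]{\emph{#1}}
\newcommand{\setcond}[2]{\left\{#1 \, : \, #2 \right\}}
\newcommand{\sprod}[2]{\left< #1 \, , \, #2 \right>}
\newcommand{\dotvar}{\, \cdot \,}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}

\newtheorem{nn}{}[section]
\newtheorem{theorem}[nn]{Theorem}
\newtheorem{proposition}[nn]{Proposition}
\newtheorem{lemma}[nn]{Lemma}
\newtheorem{corollary}[nn]{Corollary}
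\theoremstyle{definition}
\newtheorem{example}[nn]{Example}
\newtheorem{remark}[nn]{Remark}

\begin{document}

\maketitle

\begin{abstract}
For a rational polyhedron $P$ in $\real^d$ with integer hull $P_I$, let $\ell(P)$ be the supremum of the lattice lengths of segments in $P$ that meet $P_I$ in one endpoint and nowhere else. It is well known that the Chv\'atal rank of $P$ is at least $\ell(P)$. We prove that it is at most $O(d^{10})\,(\ell(P)+1)$, whatever the coefficients of $P$ are. More generally, we describe all iterated Chv\'atal-Gomory closures of $P$ from the inside, without reference to cuts, up to the same factor in the number of rounds. It follows that an integral matrix with $d$ columns and subdeterminants bounded by $\Delta$ has Chv\'atal rank $O(d^{11}\Delta)$, and that in fixed dimension the Chv\'atal rank can be approximated within a constant factor in polynomial time.
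\end{abstract}

\noindent\emph{2020 Mathematics Subject Classification:} Primary 90C10; Secondary 52B20, 52C07, 90C57.

\smallskip
\noindent\emph{Keywords:} Chv\'atal-Gomory closure; Chv\'atal rank; cutting plane; flatness theorem; integer hull; subdeterminant.

\section{Introduction}

Our reference for polyhedra and lattices is \cite{Sch86}. Throughout, $d \in \natur=\{1,2,\ldots\}$, the origin is written as $o$, the scalar product as $\sprod{\dotvar}{\dotvar}$, and $[n]$ means $\{1,\ldots,n\}$. The support function of $K\subseteq \real^d$ is $h_K(u):=\sup_{x\in K}\sprod{u}{x}$, and $h_K(u)+h_K(-u)$ is the \term{width} of $K$ in direction $u$. Let $P$ be a rational polyhedron in $\real^d$. Its \term{integer hull} is $P_I:=\conv(P\cap\integer^d)$ and its \term{Chv\'atal-Gomory closure} is
\[
	P' := \setcond{x\in\real^d}{\sprod{u}{x}\le \floor{h_P(u)} \quad \forall u\in\integer^d}.
\]
Put $P^{(0)}:=P$ and $P^{(t)}:=(P^{(t-1)})'$. The \term{Chv\'atal rank} $\rk(P)$ is the least $t$ with $P^{(t)}=P_I$. It is finite by results of Chv\'atal \cite{Chv73} and Schrijver \cite{Sch80}.

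Averkov \cite{Ave12}, strengthening a theorem of Andersen, Louveaux and Weismantel \cite{ALW10}, showed that every closure arising from polyhedra of bounded max-facet-width is finitely generated. The polyhedrality of the Chv\'atal-Gomory closure and of the split closure are the two classical instances. Such results allow closures to be iterated within the class of rational polyhedra, and this is how they enter convergence proofs \cite{DW12}. They do not tell us what a given number of rounds achieves. For the split closure of a pure integer program, Bhardwaj and Narayanan \cite{BN26} recently proved that $P_I$ is reached after a number of rounds polynomial in the encoding length of $P$. For the Chv\'atal-Gomory closure this fails in the plane: the triangle
\begin{equation} \label{triangle}
	T_n:=\conv\{(0,0),\,(1,0),\,(1/2,n)\} \qquad (n\in\natur)
\end{equation}
has rank at least $n$, because one round shortens its vertical altitude by at most one. We show that, apart from a factor polynomial in $d$, the mechanism at work in \eqref{triangle} is the only one that can slow down the Chv\'atal-Gomory procedure.

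Given $t\in\natur$, we say that a closed convex set $S$ with $P_I\subseteq S\subseteq P$ is \term{$t$-saturated} in $P$ if
\begin{equation} \label{rule}
	q\in S,\quad v\in\integer^d,\quad \lambda\ge t,\quad q+\lambda v\in P \qquad\Longrightarrow\qquad q+(\lambda-t)v\in S.
\end{equation}
That is, moving from a point of $S$ in an integral direction, one stays in $S$ as long as $P$ has room for $t$ more steps. The set $P$ is $t$-saturated, and so is any intersection of $t$-saturated sets. Hence there is a smallest $t$-saturated set, which we denote by $P^{[t]}$. While $P^{(t)}$ is obtained by cutting $P$ down, $P^{[t]}$ is obtained by growing $P_I$. Our main result says that the two processes agree up to a rescaling of $t$.

\begin{theorem} \label{sandwich:thm}
	There are numbers $\kappa(d)\in\natur$ with $\kappa(d)=O(d^{10})$ such that every rational polyhedron $P$ in $\real^d$ satisfies
	\[
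		P^{(\kappa(d)\, t)} \subseteq P^{[t]} \subseteq P^{(t)} \qquad \forall t\in\natur.
	\]
\end{theorem}

Thus the number of rounds needed to derive a given inequality, or to cut off a given point, can be read off from the sets $P^{[t]}$ up to the factor $\kappa(d)$. For the rank of $P$ a single segment is enough. We define the \term{overhang} $\ell(P)$ as the supremum of all $\lambda>0$ for which there exist $q\in P_I$ and $v\in\integer^d$ with
\begin{equation} \label{overhang}
	q+sv \in P\setminus P_I \qquad \forall s\in(0,\lambda].
\end{equation}
If there is no such $\lambda$, we let $\ell(P):=0$.

\begin{theorem} \label{rank:thm}
	Every rational polyhedron $P$ in $\real^d$ satisfies
	\[
		\ell(P) \le \rk(P) \le \kappa(d)\,(\ell(P)+1).
	\]
\end{theorem}

The inclusion $P^{[t]}\subseteq P^{(t)}$ and the inequality $\ell(P)\le\rk(P)$ come from the lower-bound argument of Chv\'atal, Cook and Hartmann \cite{CCH89}; see also \cite{CDDFG15}. Our contribution is the converse. To our knowledge it was not known even with an arbitrary function of $d$ in place of $\kappa(d)$. Note that $\kappa(d)$ depends neither on the number of inequalities describing $P$ nor on their coefficients. Earlier upper bounds concern the worst case within a class of polyhedra. If $P_I=\emptyset$, one has $\rk(P)\le d^{O(d)}$ by \cite{CCT87}. If $P\subseteq[0,1]^d$, Eisenbrand and Schulz \cite{ES03} proved $\rk(P)=O(d^2\log d)$, and Del Pia \cite{DP26} improved this to $O(d^2)$. In the cube these bounds are better than ours; we have not tried to optimize the exponent. Some polynomial factor is unavoidable, since $\ell(P)\le 1$ in the cube, where Rothvo\ss{} and Sanit\`a \cite{RS17} found polytopes of rank $\Omega(d^2)$.

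The overhang is often easy to estimate, and we give three applications. Cook, Gerards, Schrijver and Tardos \cite{CGST86} showed that the rank of $\setcond{x\in\real^d}{Ax\le b}$ is bounded independently of $b$; see also \cite[\S23.4]{Sch86}. If $A$ is integral and its subdeterminants are at most $\Delta$ in absolute value, their bound has the form $c(d)\Delta^{d+1}$ with $c(d)$ superexponential. We replace it by a bound that is polynomial in $d$ and linear in $\Delta$.

\begin{corollary} \label{matrix:cor}
	Let $A\in\integer^{m\times d}$ be a matrix of rank $d$ whose $d\times d$ subdeterminants are at most $\Delta$ in absolute value. Let $P=\setcond{x\in\real^d}{b'\le Ax\le b}$, where the components of $b'$ and $b$ are rational or infinite. Then $\ell(P)\le d\Delta+1$, and so $\rk(P)=O(d^{11}\Delta)$.
\end{corollary}

By appending the identity matrix to $A$ one covers the setting of \cite{CGST86}, with arbitrary bounds on the variables. The second application is algorithmic.

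\begin{corollary} \label{algorithm:cor}
	For fixed $d$, the Chv\'atal rank of a rational polyhedron in $\real^d$, given by linear inequalities, can be approximated within the factor $2\kappa(d)$ in polynomial time.
\end{corollary}

The work closest to ours is that of Conforti, Del Pia, Di Summa, Faenza and Grappe \cite{CDDFG15}. For a nonempty integral polytope $Q$ they consider the \term{reverse rank} $\rk^*(Q)$, which is the supremum of $\rk(P)$ over all rational polyhedra $P$ with $P_I=Q$. They prove that $\rk^*(Q)$ is finite if and only if
\begin{equation} \label{reverse:condition}
	\text{the relative interior of $Q+\real v$ meets $\integer^d$ for every $v\in\integer^d\setminus\{o\}$.}
\end{equation}
Theorem~\ref{rank:thm} gives a short proof that \eqref{reverse:condition} is sufficient, together with a bound.

\begin{corollary} \label{reverse:cor}
	For every $d$ there is a constant $C(d)$ with the following property. If $Q$ is a nonempty integral polytope in $\real^d$ with at most $n$ integral points on any line, then either $\rk^*(Q)=+\infty$ or $\rk^*(Q)\le C(d)\, n$.
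\end{corollary}

The linear dependence on $\Delta$ and on $n$ in Corollaries~\ref{matrix:cor} and~\ref{reverse:cor} is best possible (see Example~\ref{sharp:example} in Section~\ref{sect:corollaries}).

\section{Proofs of Theorem~\ref{sandwich:thm} and Theorem~\ref{rank:thm}} \label{sect:proofs}

We write `$\lin$' for the linear hull and `$\rec$' for the recession cone. For $L>0$, an \term{$L$-segment} in $\real^k$ is a segment $[p,p+Lv]$ with $p\in\real^k$ and $v\in\integer^k\setminus\{o\}$. A \term{lattice projection} is a linear map $\pi:\real^d\to\real^k$ with $\pi(\integer^d)=\integer^k$. Every subspace spanned by integral vectors is the kernel of a lattice projection.

The plan is as follows. In Proposition~\ref{cap:prop} we show that, in any lattice projection, a cap beyond the integer hull disappears quickly unless it contains a long segment. A point outside $P^{[t]}$ that survives many rounds therefore yields a long segment. We project along this segment and repeat. After at most $d$ steps the segments combine into one that violates \eqref{rule}. Projecting along long directions is a familiar device in the geometry of numbers; see \cite{KL88}.

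We rely on two known results.

\begin{theorem} {\upshape (\cite{Sch80}, \cite[\S16.2 and \S23.1]{Sch86})} \label{schrijver:thm}
	Let $P$ be a rational polyhedron.
	\begin{enumerate}[I.]
		\item The sets $P'$ and $P_I$ are rational polyhedra with $P_I\subseteq P'\subseteq P$. If $P_I\ne\emptyset$, then $\rec(P_I)=\rec(P)$.
		\item Every face $F$ of $P$ satisfies $F'=P'\cap F$.
	\end{enumerate}
\end{theorem}

By induction, Part~II gives $F^{(r)}=P^{(r)}\cap F$ for all $r$. The second result is the flatness theorem, with the bound of Reis and Rothvoss.

\begin{theorem} {\upshape \cite{RR23}} \label{flatness:thm}
	There is an integer $\omega=\omega(d)\ge d$, with $\omega=O(d\log^a(2d))$ for an absolute constant $a$, such that the following holds. If $k\in[d]$ and $K$ is a $k$-dimensional compact convex set in $\real^k$ with $K\cap\integer^k=\emptyset$, then $K$ has width at most $\omega$ in some direction from $\integer^k\setminus\{o\}$.
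\end{theorem}

The conclusion also holds for every nonempty rational polyhedron $K$ without integral points. If $\dim(K)<k$, some integral direction has width zero. Otherwise, exhaust $K$ by an increasing sequence of $k$-dimensional polytopes. The first of them has width at most $\omega$ in only finitely many integral directions, so one direction works for the whole sequence.

\begin{lemma} \label{rounding:lem}
	Let $w_1,\ldots,w_k\in\integer^d$ be linearly independent and let $a_i\in w_i+\lin(w_1,\ldots,w_{i-1})$ for $i\in[k]$. Let $p\in\lin(w_1,\ldots,w_k)$. Then there are $\gamma_1,\ldots,\gamma_k\in\real$, each in a prescribed closed interval of length one, such that $p+\sum_{i=1}^k\gamma_i a_i\in\integer w_1+\cdots+\integer w_k$.
\end{lemma}
\begin{proof}
	This is nearest-plane rounding \cite{Bab86}. For $i=k,\ldots,1$ choose $\gamma_i$ so that the coefficient of $w_i$ becomes an integer. This choice does not affect the coefficients of $w_{i+1},\ldots,w_k$.
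\end{proof}

We first treat polyhedra without integral points. In fixed dimension the bound of \cite{CCT87} would be sufficient, but we need a polynomial bound to keep $\kappa(d)$ polynomial. The proof uses a bounded convex potential whose maximum decreases as the rounds proceed. A different convex potential is used in this way for the split closure in \cite{BN26}. For the rest of the paper let
\[
	\tau:=260\, d^3\omega^2.
\]

\begin{proposition} \label{empty:prop}
	If $P$ is a rational polyhedron in $\real^d$ with $P\cap\integer^d=\emptyset$, then $P^{(\tau-1)}=\emptyset$.
\end{proposition}
\begin{proof}
	Let $Y:=16d^2\omega$ and $M:=Y\omega+1$. A \term{flag} is a sequence $g=(g_1,\ldots,g_k)$, with $0\le k\le d$, of affine functions that are nonpositive on $P$ and whose gradients $a_i$ satisfy $a_i\in w_i+\lin(w_1,\ldots,w_{i-1})$ for some basis $w_1,\ldots,w_d$ of $\integer^d$. A \term{multiplier} for $g$ is a nonnegative vector $y\in\real^k$ with $\sum_{i} y_ia_i\in\integer^d$. With such a pair we associate the affine function
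	\[
		f_{g,y}(x):=\sum_{i=1}^k\Bigl(y_i\,g_i(x)+M-\frac{(y_i-Y)^2}{4d}\Bigr).
	\]
	If $P^{(r)}\neq\emptyset$, let $\Phi_r$ be the supremum of $f_{g,y}(x)$ over all flags $g$, all multipliers $y$ for $g$ and all $x\in P^{(r)}$. We have $0\le\Phi_r\le dM$, where the lower bound comes from the empty flag. We claim that
	\begin{equation} \label{decrease}
		P^{(r+3)}\ne\emptyset \quad\Longrightarrow\quad \Phi_{r+3}\le\Phi_r-1/5.
	\end{equation}
	This implies $P^{(15dM+3)}=\emptyset$, which is enough because $15dM+3\le\tau-1$.

	Suppose that \eqref{decrease} fails. Then there are $f=f_{g,y}$ and $x\in P^{(r+3)}$ with $f(x)>\Phi_r-1/5$. Since $f(x)>-1$, every $i\in[k]$ satisfies
	\[
		(y_i-Y)^2\le 4d\,(dM+1)\le 8d^2\omega Y=Y^2/2,
	\]
	and hence $y_i\ge 1$.

	The gradient $u=\sum_i y_ia_i$ of $f$ is integral. As $f\le\Phi_r$ on $P^{(r)}$, we have $h_{P^{(r)}}(u)<\sprod{u}{x}+1$. So $\beta:=\floor{h_{P^{(r)}}(u)}$ satisfies $\beta-1<\sprod{u}{x}\le\beta$. Consider the face
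	\[
		F:=\setcond{z\in P^{(r+1)}}{\sprod{u}{z}=\beta}
	\]
	of $P^{(r+1)}$. If $F$ were disjoint from $P^{(r+2)}$, we would get $h_{P^{(r+2)}}(u)<\beta$ and thus $\sprod{u}{x}\le\beta-1$. Therefore $F'\ne\emptyset$ by Theorem~\ref{schrijver:thm}.II. On $F$ we have $f\ge f(x)>\Phi_r-1/5$.

	Next we show that $w_1,\ldots,w_k$ take integral values on $F'$. Let $j\in[k]$. Lemma~\ref{rounding:lem}, applied to $w_1,\ldots,w_{j-1}$ and $p=a_j-w_j$, provides $\gamma\in[0,1]^k$ with $\gamma_j=1$ and $\gamma_i=0$ for $i>j$ such that
	\[
		\bar w_j:=\sum_{i=1}^k\gamma_ia_i\ \in\ w_j+\integer w_1+\cdots+\integer w_{j-1}.
	\]
	Both $y+\gamma$ and $y-\gamma$ are multipliers for $g$. So for all $z,\bar z\in F$,
	\[
		2\Phi_r\ge f_{g,y+\gamma}(z)+f_{g,y-\gamma}(\bar z)=f(z)+f(\bar z)+\sprod{\bar w_j}{z-\bar z}-\frac{1}{2d}\sum_{i=1}^k\gamma_i^2.
	\]
	Hence the width of $F$ in direction $\bar w_j$ is at most $2/5+1/2<1$. The two cuts with normals $\pm\bar w_j$ now force $\sprod{\bar w_j}{z}\in\integer$ for $z\in F'$. By induction on $j$, the same holds for $w_j$.

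	Fix $z\in F'$. Since $z\notin\integer^d$, we have $k<d$. In the coordinates given by $w_{k+1},\ldots,w_d$, the slice
	\[
		R:=\setcond{p\in P}{\sprod{w_i}{p-z}=0\quad\forall i\in[k]}
	\]
	is a nonempty rational polyhedron in $\real^{d-k}$ without integral points. By Theorem~\ref{flatness:thm}, after a unimodular change of $w_{k+1},\ldots,w_d$, the width of $R$ in direction $w_{k+1}$ is at most $\omega$. By linear programming duality there are $\lambda_1,\ldots,\lambda_k\in\real$ such that
	\[
		g_{k+1}(p):=\sprod{w_{k+1}}{p}-h_R(w_{k+1})+\sum_{i=1}^k\lambda_i\sprod{w_i}{p-z}
	\]
	is nonpositive on $P$. Thus $\tilde g:=(g_1,\ldots,g_{k+1})$ is a flag, and $g_{k+1}(z)\ge-\omega$. Let $a_{k+1}$ be the gradient of $g_{k+1}$, and put $\eta_i:=g_i(z)-(y_i-Y)/(2d)$ for $i\in[k]$. Apply Lemma~\ref{rounding:lem} to the point $Y(a_{k+1}-w_{k+1})$, prescribing $\gamma_i\in[0,1]$ if $\eta_i\ge0$ and $\gamma_i\in[-1,0]$ otherwise. Then $\tilde y:=(y_1+\gamma_1,\ldots,y_k+\gamma_k,Y)$ is a multiplier for $\tilde g$, and
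	\[
		f_{\tilde g,\tilde y}(z)=f(z)+\sum_{i=1}^k\Bigl(\gamma_i\eta_i-\frac{\gamma_i^2}{4d}\Bigr)+Yg_{k+1}(z)+M\ge f(z)-\frac14+1>\Phi_r.
	\]
	As $z\in P^{(r)}$, this contradicts the definition of $\Phi_r$.
\end{proof}

In the usual way (compare \cite[\S23.4]{Sch86}), a bound for polyhedra without integral points gives steady progress in every integral direction.

\begin{lemma} \label{progress:lem}
	Let $P$ be a rational polyhedron in $\real^d$ with $P_I\ne\emptyset$. Let $u\in\integer^d$ satisfy $h_P(u)<+\infty$, and let $G\ge0$. Then for some integer $0 \le r\le\tau(G+2)$ one has $h_{P^{(r)}}(u)=h_{P_I}(u)$ or $h_{P^{(r)}}(u)<h_P(u)-G$.
\end{lemma}
\begin{proof}
	Suppose that $h_{P^{(j)}}(u)\le\beta$ for an integer $\beta>h_{P_I}(u)$. The possibly empty face of $P^{(j)}$ on which $\sprod{u}{\dotvar}=\beta$ has no integral points. By Proposition~\ref{empty:prop} and Theorem~\ref{schrijver:thm}.II it is disjoint from $P^{(j+\tau-1)}$. Hence $h_{P^{(j+\tau)}}(u)\le\beta-1$. Since $h_{P_I}(u)$ is an integer, induction on $n\ge0$ yields
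	\[
		h_{P^{(1+n\tau)}}(u)\le\max\bigl\{h_{P_I}(u),\ \floor{h_P(u)}-n\bigr\}.
	\]
	Take $n=\floor{G}+1$.
\end{proof}

For a long vector $u$ this progress is too slow. Following Eisenbrand and Schulz \cite{ES03}, we first deal with shorter integral vectors that approximate the direction of $u$. A uniform bound on the approximation errors would cost a logarithmic factor. For the cube, Rothvo\ss{} and Sanit\`a \cite{RS17} suggested that simultaneous Diophantine approximation might avoid such a loss, and Del Pia \cite{DP26} removed it. We use the following pigeonhole estimate, which holds in every norm.

\begin{lemma} \label{scales:lem}
	Let $\|\dotvar\|$ be a norm on $\real^k$ in which every point is within distance $\mu$ of $\integer^k$, and let $u\in\real^k$. Then for $j\in\natur$ there are $u_j\in\integer^k$ and $s_j\in[\frac12 3^{-j},\frac32 3^{-j}]$ such that the numbers $\delta_j:=\|u_j-s_ju\|$ satisfy $\delta_j\le\mu$ and $\sum_{j\in\natur}\delta_j\le4k\mu$.
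\end{lemma}
\begin{proof}
	Choose $u_j$ and $s_j$ so that $\delta_j$ is minimal. Clearly $\delta_j\le\mu$. Let $0<\delta\le\mu$, and let $N$ be a finite set of indices $j$ with $\delta_j\ge\delta$. Consider the points $\sum_{j\in E}3^{-j}u$ with $E\subseteq N$. If $j$ is the least index at which two sets $E$ differ, the corresponding points differ by $\pm su$ with $s\in[\frac12 3^{-j},\frac32 3^{-j}]$. So these $2^{|N|}$ points have pairwise distances at least $\delta$, even after each of them is moved by an integral vector into the ball of radius $\mu$ about $o$. The open balls of radius $\delta/2$ about the moved points are disjoint, and comparing volumes gives $2^{|N|}\le(1+2\mu/\delta)^k\le(3\mu/\delta)^k$. Consequently,
	\[
		\sum_{j\in\natur}\delta_j=\int_0^\mu\bigl|\setcond{j}{\delta_j\ge\delta}\bigr|\,\mathrm{d}\delta\le k\int_0^\mu\log_2\frac{3\mu}{\delta}\,\mathrm{d}\delta=k\mu\log_2(3\mathrm{e})\le4k\mu. \qedhere
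	\]
\end{proof}

The next lemma shows that the approximation errors need only be controlled on a cap.

\begin{lemma} \label{local:lem}
	Let $K$ be a polyhedron in $\real^k$, let $c\in\real^k$ and $\beta<h_K(c)<+\infty$, and put $C:=\setcond{y\in K}{\sprod{c}{y}\ge\beta}$. Let $b\in\real^k$ and $s,\delta\ge0$ be such that $C$ has width at most $\delta$ in direction $b-sc$ and $s\,(h_K(c)-\beta)\ge\delta$. Then
	\[
		\sprod{b}{y-x}\le s\bigl(\max\{\sprod{c}{y},\beta\}-\sprod{c}{x}\bigr)+\delta \qquad \forall x\in C,\ y\in K.
	\]
\end{lemma}
\begin{proof}
	For $y\in C$ this is clear. Let $y\in K\setminus C$, let $p$ maximize $\sprod{c}{\dotvar}$ on $K$, and let $y_0$ be the point of $[p,y]$ with $\sprod{c}{y_0}=\beta$. Then $\sprod{b}{y_0-p}\le -s(h_K(c)-\beta)+\delta\le0$. Hence $\sprod{b}{y}\le\sprod{b}{y_0}$, and the inequality for $y$ follows from the one for $y_0\in C$.
\end{proof}

In the following proposition the inequality may have arbitrary real coefficients, and $\pi(P_I)$ need not be the integer hull of $\pi(P)$.

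\begin{proposition} \label{cap:prop}
	Let $P$ be a rational polyhedron in $\real^d$ with $P_I\neq\emptyset$, let $\pi:\real^d\to\real^k$ be a lattice projection with $k\ge1$, and let $L\in\natur$. Let $\sprod{c}{y}\le\beta$ be valid for $\pi(P_I)$. If the cap $\setcond{y\in\pi(P)}{\sprod{c}{y}\ge\beta}$ contains no $L$-segment, then $\sprod{c}{y}\le\beta$ is valid for $\pi(P^{(T)})$, where $T:=90\,\tau d\omega L$.
\end{proposition}
\begin{proof}
	Put $K:=\pi(P)$, $K_r:=\pi(P^{(r)})$, $Q:=\pi(P_I)$ and $\mu:=\omega L$. Let $x\in K$ satisfy $\sprod{c}{x}>\beta$. We have to show $x\notin K_T$. By Theorem~\ref{schrijver:thm}.I the value $h_K(c)$ is finite, and after scaling we may assume $h_K(c)=\beta+1$.

	\emph{Step 1: a norm adapted to the cap.} Let $C:=\setcond{y\in K}{\sprod{c}{y}\ge\beta-1}$. The homothety with ratio $1/2$ centered at a maximizer of $\sprod{c}{\dotvar}$ on $K$ maps $C$ into the given cap. So $C$ contains no $2L$-segment. The cone $\rec(C)$ is a face of the rational cone $\rec(K)$ and contains no nonzero integral vector. Hence $C$ is bounded. Adding a small ball about $o$ to $C-C$, we obtain an $o$-symmetric $k$-dimensional compact convex set $D\supseteq C-C$ with $D\cap2L\integer^k=\{o\}$.

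	We use the norm $\|b\|:=h_D(b)$. The width of $C$ in direction $b$ is at most $\|b\|$. The unit ball of this norm is the polar of $D$, so its support function exceeds $1/(2L)$ on $\integer^k\setminus\{o\}$. Thus a ball of radius $\mu$ has width larger than $\omega$ in all nonzero integral directions. By Theorem~\ref{flatness:thm}, every point of $\real^k$ is within distance $\mu$ of $\integer^k$.

	\emph{Step 2: an integral substitute for $c$.} We find $u\in\integer^k$ such that
	\begin{equation} \label{substitute}
		h_Q(u)<\sprod{u}{x}, \qquad \setcond{y\in K}{\sprod{u}{y-x}\ge0}\subseteq C, \qquad h_K(u)-\sprod{u}{x}\le(8d\mu)^d.
	\end{equation}
	Let $B$ be the finite set of all $b\in\integer^k$ with $\|b-3\mu c\|\le2\mu$. Given $y\in\real^k$, let $a$ maximize $\sprod{\dotvar}{y}$ on the ball of radius $\mu$ about $o$. An integral point $b$ within distance $\mu$ of $3\mu c+a$ belongs to $B$ and satisfies $\sprod{b-3\mu c}{y}\ge0$. Since $y$ was arbitrary, $3\mu c\in\conv(B)$. By Carath\'eodory's theorem, $c$ is a nonnegative combination of vectors $b_1,\ldots,b_n\in B$ with $n\in[k]$. The width of $C$ in direction $b_i$ is at most $6\mu+2\mu=8\mu$. Lemma~\ref{local:lem}, applied to $C$ with $s=3\mu$ and $\delta=2\mu$, gives
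	\begin{equation} \label{outside}
		\sprod{b_i}{y-x}\le3\mu\,(\beta-1-\sprod{c}{x})+2\mu<0 \qquad \forall y\in K\setminus C.
	\end{equation}

	Let $X:=\pi(P\cap\integer^d)$, so that $Q=\conv(X)$. If $X\cap C=\emptyset$, put $u:=b_1$. Otherwise let $z^*$ maximize $\sprod{c}{\dotvar}$ on the finite set $X\cap C$, and consider the pointed cone
	\[
		\Gamma:=\Bigl\{\alpha\in\real^n \,:\, \alpha\ge o,\ \ \sum_{i=1}^n\alpha_i\sprod{b_i}{z-z^*}\le0\quad\forall z\in X\cap C\Bigr\}.
	\]
	The coefficients in this description are integers of absolute value at most $8\mu$. By Cramer's rule, $\Gamma$ is generated by integral vectors with components at most $(n-1)!\,(8\mu)^{n-1}$. The vector of coefficients expressing $c$ through $b_1,\ldots,b_n$ lies in $\Gamma$, and $\sprod{c}{x-z^*}>0$. So for one of the generators $\alpha$, the vector $u:=\sum_i\alpha_ib_i$ satisfies $\sprod{u}{x-z^*}>0$.

	In both cases $u$ is a nontrivial nonnegative integral combination of $b_1,\ldots,b_n$, and $\sprod{u}{z}<\sprod{u}{x}$ for all $z\in X\cap C$. By \eqref{outside}, this inequality also holds for all $z\in K\setminus C$. As $u$ takes integral values on $X$, we obtain the first two assertions of \eqref{substitute}. The third follows from the second, because the width of $C$ in direction $u$ is at most $n!\,(8\mu)^n\le(8d\mu)^d$.

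	\emph{Step 3: passing through the scales.} Put $H_r:=\max\{0,\,h_{K_r}(u)-\sprod{u}{x}\}$, and let $J\ge0$ be the least integer with $3^{-J}H_0\le6\mu$. Since $8d\mu\le8\mu^2\le9^\mu$, we have $J\le2d\mu$. Take $u_j,s_j,\delta_j$ from Lemma~\ref{scales:lem}, and let $u_0:=u$ and $s_0:=1$. For $j\in[J]$ the minimality of $J$ gives $s_jH_0>\mu\ge\delta_j$. So Lemma~\ref{local:lem} can be applied to the cap of $K$ in \eqref{substitute}, and it yields
	\[
		\sprod{u_j}{y-x}\le s_j\max\{\sprod{u}{y-x},0\}+\delta_j \qquad\forall y\in K.
	\]
	In particular, for $j\in[J]$ and all $r$,
	\[
		h_{K_r}(u_j)\le\sprod{u_j}{x}+s_jH_r+\delta_j \qquad\text{and}\qquad h_Q(u_j)\le\sprod{u_j}{x}+\delta_j.
	\]

	We divide the rounds into consecutive phases $j=J,J-1,\ldots,0$. If phase $j$ starts after $r$ rounds, we apply Lemma~\ref{progress:lem} to $P^{(r)}$, the vector $\pi^\top u_j\in\integer^d$ and $G_j:=s_jH_r$. The phase ends after the number of further rounds supplied by the lemma, say at $\bar r\le r+\tau(G_j+2)$.

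	If $j\ge1$, both alternatives of the lemma imply $h_{K_{\bar r}}(u_j)\le\sprod{u_j}{x}+\delta_j$. If moreover $H_{\bar r}>0$, a maximizer $y$ of $\sprod{u}{\dotvar}$ on $K_{\bar r}$ lies in $C$, and so
	\[
		s_jH_{\bar r}-\delta_j\le\sprod{u_j}{y-x}\le\delta_j.
	\]
	Thus $H_{\bar r}\le2\delta_j/s_j$ in any case, and $s_{j-1}\le9s_j$ gives $G_{j-1}\le18\delta_j$. If $j=0$, both alternatives imply $h_{K_{\bar r}}(u)<\sprod{u}{x}$, so that $x\notin K_{\bar r}$. Finally, $G_J=s_JH_0\le9\mu$. Hence the total number of rounds is at most
	\[
		\tau\Bigl(9\mu+18\sum_{j=1}^J\delta_j+2(J+1)\Bigr)\le\tau\,(9\mu+72d\mu+4d\mu+2)\le T. \qedhere
	\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sandwich:thm}]
	For the second inclusion it is enough to check that $P^{(t)}$ is $t$-saturated. Let $q\in P^{(t)}$, $v\in\integer^d$, $\lambda\ge t$ and $q+\lambda v\in P$. We show by induction that $q_j:=q+(\lambda-j)v$ lies in $P^{(j)}$ for $j=0,\ldots,t$. Let $j\ge1$ and $u\in\integer^d$. If $\sprod{u}{v}\le0$, then $\sprod{u}{q_j}\le\sprod{u}{q}$, where $q\in P^{(j)}$. If $\sprod{u}{v}\ge1$, then $\sprod{u}{q_j}\le\sprod{u}{q_{j-1}}-1$, where $q_{j-1}\in P^{(j-1)}$. In both cases $\sprod{u}{q_j}\le\floor{h_{P^{(j-1)}}(u)}$, as required.

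	For the first inclusion we put
	\[
		L:=(d+2)\,t, \qquad T:=90\,\tau d\omega L, \qquad \kappa(d):=90\,\tau d^2(d+2)\,\omega.
	\]
	Then $\kappa(d)\,t=dT$ and $\kappa(d)=O(d^6\omega^3)=O(d^{10})$. If $P_I=\emptyset$, then $P^{(dT)}=\emptyset$ by Proposition~\ref{empty:prop}. So let $P_I\ne\emptyset$, write $S:=P^{[t]}$, and suppose that there is a point $x_0\in P^{(dT)}\setminus S$.

	Starting with $I_0:=\{x_0\}$, we construct segments $I_1,I_2,\ldots$ and linearly independent vectors $w_1,w_2,\ldots\in\integer^d$ with the following properties, where $W_i:=\lin(w_1,\ldots,w_i)$:
	\begin{enumerate}[(a)]
		\item $I_i=[x_i,x_i+Lv_i]\subseteq P^{((d-i)T)}$ with $v_i\in w_i+W_{i-1}$, for $i\ge1$;
		\item the set $Z_i:=\frac{1}{i+1}(I_0+\cdots+I_i)$ is disjoint from $S$.
	\end{enumerate}
	Assume that $I_0,\ldots,I_i$ have been constructed. By convexity, $Z_i\subseteq P^{((d-i)T)}$. Let $\pi$ be a lattice projection with kernel $W_i$. It maps $Z_i$ to a single point $x$. If $x$ lies in the topological closure of $\pi(S)$, we stop. This does not happen for $i=0$, and it happens for $i=d$ at the latest.

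	Otherwise some inequality $\sprod{c}{y}\le\beta$ is valid for $\pi(S)$ and violated by $x$. It is then valid for $\pi(P_I)$ but not for $\pi(P^{((d-i)T)})$. Proposition~\ref{cap:prop}, applied to $P^{((d-i-1)T)}$, shows that $\pi(P^{((d-i-1)T)})$ contains an $L$-segment on which $\sprod{c}{\dotvar}\ge\beta$. Lift its endpoints to points $x_{i+1}$ and $x_{i+1}+Lv_{i+1}$ of $P^{((d-i-1)T)}$. As $\pi(v_{i+1})$ is a nonzero integral vector, we have $v_{i+1}\in w_{i+1}+W_i$ for some $w_{i+1}\in\integer^d\setminus W_i$. This gives (a). On $Z_{i+1}=\frac{i+1}{i+2}Z_i+\frac{1}{i+2}I_{i+1}$ we have $\sprod{c}{\pi(\dotvar)}>\beta$, which gives (b).

	Now let $i\in[d]$ be the index at which we stop, and let $\pi$ and $x$ be as above. The parallelepiped $E:=\sum_{j=1}^i[-\frac12v_j,\frac12v_j]$ is the unit ball of a norm $\|\dotvar\|_E$ on $W_i$. The set $Z_i$ is a translate of $\frac{L}{i+1}E$, and $\frac{L}{i+1}>t$. Choose a point $p$ in the relative interior of $S$ and put $Z:=(1-\eps)Z_i+\eps p$, where $0<\eps<1$. Since $\pi(p)$ is in the relative interior of $\pi(S)$ and $x$ is in its closure, the point $\pi(Z)$ belongs to $\pi(S)$. Since $Z_i$ is compact and $S$ is closed, for small $\eps$ we have
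	\[
		Z=z+\rho E\subseteq P\setminus S, \qquad \rho>t, \qquad S\cap(z+W_i)\ne\emptyset,
	\]
	where $z$ is the center of $Z$.

	Let $q$ be a point of $S\cap(z+W_i)$ nearest to $z$ in the norm $\|\dotvar\|_E$. Then $\|q-z\|_E>\rho$. By Lemma~\ref{rounding:lem}, the set $\frac1\rho(z-q)+E$ contains a vector $v\in\integer^d\cap W_i$. We have $q+\rho v\in Z\subseteq P$, so \eqref{rule} yields $q+(\rho-t)v\in S$. But this point lies in $z+W_i$ and satisfies
	\[
		\|q+(\rho-t)v-z\|_E\le\frac{t}{\rho}\,\|q-z\|_E+\Bigl(1-\frac t\rho\Bigr)\|q+\rho v-z\|_E<\|q-z\|_E.
	\]
	This contradicts the choice of $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rank:thm}]
	We claim that $P_I$ is $t$-saturated if and only if $\ell(P)\le t$. A segment as in \eqref{overhang} with $\lambda>t$ violates \eqref{rule} for $S=P_I$. Conversely, let $\ell(P)\le t$, and let $q\in P_I$, $v\in\integer^d$, $\lambda\ge t$ and $q+\lambda v\in P$. If $s\in[0,\lambda]$ is maximal with $q+sv\in P_I$, then $\lambda-s\le\ell(P)\le t$. Hence $q+(\lambda-t)v\in[q,q+sv]\subseteq P_I$, which proves the claim.

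	If $\rk(P)=0$, then $\ell(P)=0$. Otherwise, Theorem~\ref{sandwich:thm} with $t=\rk(P)$ gives $P^{[t]}=P_I$, and so $\ell(P)\le\rk(P)$. On the other hand, for $t=\floor{\ell(P)}+1$ we get $P^{(\kappa(d)t)}\subseteq P^{[t]}=P_I$.
\end{proof}

\begin{remark}
	Both theorems hold for an arbitrary compact convex set $K$ in place of $P$, with $\kappa(d)+1$ in place of $\kappa(d)$. The proof of $K^{[t]}\subseteq K^{(t)}$ needs no change. For the other inclusion, $K'$ is a rational polytope by \cite{DDV14}, and $K^{[t]}\cap K'$ is $t$-saturated in $K'$. Therefore $K^{(1+\kappa(d)t)}\subseteq(K')^{[t]}\subseteq K^{[t]}$.
\end{remark}

\section{Proofs of Corollaries~\ref{matrix:cor}, \ref{algorithm:cor} and~\ref{reverse:cor}} \label{sect:corollaries}

The next lemma uses the sign-compatible decomposition from the proximity theorem of \cite{CGST86}.

\begin{lemma} \label{proximity:lem}
	Let $A$, $\Delta$ and $P$ be as in Corollary~\ref{matrix:cor}. Then every $q\in P_I$ is a convex combination of points $z\in P\cap\integer^d$ with $\|A(z-q)\|_\infty\le d\Delta$.
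\end{lemma}
\begin{proof}
	Take finitely many points of $P\cap\integer^d$ whose convex hull contains $q$, and consider the smallest axis-parallel box containing their images under $A$. Let $X$ be the set of all $z\in\integer^d$ with $Az$ in this box. It is a finite subset of $P$. Among all convex combinations $q=\sum_{z\in X}\lambda_z z$, choose one that minimizes $\sum_{z}\lambda_z\|Az\|_2^2$. It suffices to show that $\|A(\bar z-z)\|_\infty\le d\Delta$ whenever $\lambda_z,\lambda_{\bar z}>0$.

	Consider the cone of all $x\in\real^d$ such that $(Ax)_i\ge0$ whenever $(A(\bar z-z))_i\ge0$, and $(Ax)_i\le0$ whenever $(A(\bar z-z))_i\le0$. It is pointed, and by Cramer's rule it is generated by nonzero integral vectors $g$ with $\|Ag\|_\infty\le\Delta$. So $\bar z-z=\sum_j\alpha_jg_j$ with at most $d$ such generators $g_j$ and coefficients $\alpha_j\ge0$. We are done if all $\alpha_j\le1$.

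	Suppose that $\alpha_j>1$. Then $A(z+g_j)$ and $A(\bar z-g_j)$ lie componentwise between $Az$ and $A\bar z$, so $z+g_j$ and $\bar z-g_j$ belong to $X$. Moreover,
	\begin{align*}
		\|Az\|_2^2+\|A\bar z\|_2^2-\|A(z+g_j)\|_2^2-\|A(\bar z-g_j)\|_2^2
		&=2\sprod{Ag_j}{A(\bar z-z-g_j)}\\
		&\ge2(\alpha_j-1)\|Ag_j\|_2^2>0.
	\end{align*}
	Moving equal small weights from $z$ to $z+g_j$ and from $\bar z$ to $\bar z-g_j$ thus contradicts the minimality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{matrix:cor}]
	Let $q\in P_I$, $v\in\integer^d$ and $q+\lambda v\in P$ with $\lambda\ge d\Delta+1$. Let $z$ be one of the points from Lemma~\ref{proximity:lem}, and let $\sprod{a}{x}\le\beta$ be one of the inequalities defining $P$. If $\sprod{a}{v}\le0$, then $z+v$ satisfies this inequality. If $\sprod{a}{v}\ge1$, then
	\[
		\sprod{a}{z+v}\le\sprod{a}{q}+d\Delta+\sprod{a}{v}\le\sprod{a}{q+\lambda v}\le\beta.
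	\]
	Thus $z+v\in P$ for each of these points $z$, and so $q+v\in P_I$. Hence \eqref{overhang} fails. This shows $\ell(P)\le d\Delta+1$, and Theorem~\ref{rank:thm} gives the bound on the rank.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{algorithm:cor}]
	For fixed $d$, a description of $P_I$ by inequalities $\sprod{c_j}{x}\le\beta_j$ with $c_j\in\integer^d$ can be computed in polynomial time \cite{Har89,CHKM92}. If $P=P_I$, the rank is zero, so assume $P\ne P_I$. For a given $\lambda\in\natur$, a segment as in \eqref{overhang} exists if and only if, for some $j$, the system
	\[
		q\in P_I,\qquad \sprod{c_j}{q}=\beta_j,\qquad v\in\integer^d,\qquad \sprod{c_j}{v}\ge1,\qquad q+\lambda v\in P
	\]
	has a solution $(q,v)$. Lenstra's algorithm \cite{Len83} decides this in polynomial time. A solution implies $\lambda\le h_P(c_j)-\beta_j$, and this number is finite and has polynomial encoding length. So we can find in polynomial time the least $\lambda\in\{1,2,4,\ldots\}$ for which no such segment exists. Then $\ell(P)\le\lambda$, so $P^{[\lambda]}=P_I$ and $\rk(P)\le\kappa(d)\lambda$. Also $\rk(P)\ge\max\{1,\ell(P)\}\ge\lambda/2$.
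\end{proof}

\begin{proof}[Proof of Corollary~\ref{reverse:cor}]
	If \eqref{reverse:condition} fails, then $\rk^*(Q)=+\infty$ by \cite{CDDFG15}. So assume \eqref{reverse:condition}. By a theorem of Pikhurko \cite{Pik01}, there is $\eps=\eps(d)>0$ such that, if the relative interior of an integral polytope $R$ of dimension at most $d$ contains an integral point, then it contains an integral point $z$ with $z-\eps(R-z)\subseteq R$.

	Let $P$ be a rational polyhedron with $P_I=Q$, and let $q$, $v$ and $\lambda$ be as in \eqref{overhang}. Let $\pi$ be a lattice projection with kernel $\real v$. By \eqref{reverse:condition} we can choose $z$ as above for $R=\pi(Q)$. Then there is $\bar q\in Q$ with $\pi(\bar q)=z-\eps(\pi(q)-z)$. The segment
	\[
		\frac{1}{1+\eps}\,\bar q+\frac{\eps}{1+\eps}\,[q,q+\lambda v]
	\]
	lies in $P$ and on the line $\pi^{-1}(z)$. So it contains at least $\floor{\eps\lambda/(1+\eps)}$ integral points, all of which belong to $Q$. Hence $\ell(P)\le(n+1)(1+\eps)/\eps$, and Theorem~\ref{rank:thm} completes the proof.
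\end{proof}

\begin{example} \label{sharp:example}
	Let $n\ge2$. The triangle $T_n$ from \eqref{triangle} is given by
	\[
		-x_2\le0,\qquad -2nx_1+x_2\le0,\qquad 2nx_1+x_2\le2n.
	\]
	Here $\Delta=4n$, and the altitude of $T_n$ shows $\rk(T_n)\ge\ell(T_n)\ge\Delta/4$. So the order of $\Delta$ in Corollary~\ref{matrix:cor} cannot be lowered.

	Now let $Q$ be the trapezoid with vertices $(0,0)$, $(1,0)$, $(2,-2n)$ and $(-1,-2n)$. No line contains more than $2n+1$ of its integral points. Since $(0,-1)$ is an interior point of $Q$, condition \eqref{reverse:condition} holds and $\rk^*(Q)$ is finite. The union $P:=Q\cup T_n$ is a triangle with $P_I=Q$ and $\ell(P)\ge n$. Thus $\rk^*(Q)\ge n$, and the linear bound in Corollary~\ref{reverse:cor} cannot be lowered either.
\end{example}

\end{document}
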